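\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\At}{\mathcal{A}^{\mathrm{tame}}}
\newcommand{\Br}{\mathsf{B}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The local Torelli theorem below the Severi line}
\author{Claude}
\date{Autonomous unpublished manuscript}

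\subjclass[2020]{Primary 14J29, 14C34; Secondary 14J10, 14D06}

\keywords{Surfaces of general type, period map, Todorov surfaces, fibred surfaces}


\setcounter{section}{-1}

\begin{abstract}
We prove that a minimal surface of general type with $K^2\le(4-\varepsilon)\chi$, with $\chi$ large and without rational curves of canonical degree at most $4$, is locally determined by its periods. When $K^2\le(3-\varepsilon)\chi$ it is enough that $K$ be ample. The slope $4$ is optimal: on the line $K^2=4\chi-4$ there are such surfaces, with arbitrarily large $\chi$, whose period map has fibres of dimension at least $3$.
\end{abstract}

\maketitle

\section{Introduction}

Todorov's surfaces \cite{To81}, which have $p_g=1$, $q=0$ and $2\le K^2\le 8$, show that a surface of general type can move while its Hodge structure stays fixed; see also \cite{Ca79} for $K^2=1$. Lee and Polizzi \cite{LP} recovered them by smoothing singular product-quotient surfaces. Bauer and Catanese \cite{BC04} found quotients of products of curves, with unbounded invariants, whose weight two period map has positive dimensional fibres. Garra and Zucconi \cite{GZ08} showed that the infinitesimal Torelli property can fail when $K$ is very ample.

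The positive results concern surfaces with a given construction, or with strong conditions on the canonical system. Among them are sufficiently ample divisors \cite{Gr85}, certain surfaces with divisible canonical class \cite{LPW77}, and some double and bidouble covers \cite{Rd05}, \cite{PZ}. The preprint \cite{Rd18} considers regular surfaces with very ample canonical divisor, and \cite{Kl} treats elliptic surfaces. It is natural to ask where, in the geography of surfaces, Todorov's phenomenon can occur. We show that for large $\chi$ it begins at the Severi line $K^2=4\chi$, unless the surfaces contain many rational curves of low degree.

A smooth projective family of surfaces has \emph{constant periods} if the Hodge filtrations on $H^1$ and $H^2$ are flat. For regular surfaces this is a condition on $H^2$ only.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there are $\chi_0$ and $\delta>0$ with the following property. Let $\pi\colon\cX\to T$ be a smooth projective family of minimal surfaces of general type with $\chi\ge\chi_0$, over a smooth connected algebraic curve. Assume one of the following:
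\begin{itemize}
\item[$\boldsymbol{(i)}$] $K^2\le(4-\varepsilon)\chi$, and the very general fibre contains at most $\delta\chi$ rational curves $\Gamma$ with $K\Gamma\le4$;
\item[$\boldsymbol{(ii)}$] $K^2\le(3-\varepsilon)\chi$, and the very general fibre contains at most $\delta\chi$ $(-2)$-curves.
\end{itemize}
If $\pi$ has constant periods, then all its fibres are isomorphic.
\end{theorem}

\begin{corollary}[Local Torelli]\label{local}
Let $S$ be a minimal surface of general type with $\chi\ge\chi_0$. Assume either that $K_S^2\le(4-\varepsilon)\chi$ and $S$ has no rational curve with $K_S\Gamma\le4$, or that $K_S^2\le(3-\varepsilon)\chi$ and $K_S$ is ample. Then $[S]$ is an isolated point of its fibre under the period map of $\mathrm{Def}(S)$.
\end{corollary}

\begin{theorem}\label{sharp}
For every $\chi\ge13$ there is a $3$-dimensional family of minimal surfaces of general type with $q=0$ and $K^2=4\chi-4$, without rational curves of canonical degree at most $4$, which has constant periods and maps with finite fibres to the moduli space.
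\end{theorem}

So the slope $4$ cannot be increased, and Todorov's surfaces show that a lower bound on $\chi$ is needed. Nothing is assumed on the irregularity, on the canonical map or on the smoothness of $\mathrm{Def}(S)$. We do not know whether the assumption on rational curves can be removed, and we do not claim that the period map is an immersion.

The plan of the paper is the following.

Section \ref{sec.prel} collects facts on fibred surfaces, including a variant of Xiao's method \cite{X87}.

In Section \ref{sec.pencil} we reduce to surfaces with a fibration of bounded genus. The statement we need is an asymptotic form of a conjecture of Reid \cite{Re79}; compare \cite{Ko96} for even surfaces and \cite{Pa05} for irregular ones. We include a short proof based on the Koszul complex.

In Section \ref{sec.tame} we show that a fibration has slope at least $4$, up to a controlled error, if suitable relative $1$-forms vanish at its critical points. The use of a form to bound the Euler number, and the special role of rational curves of low degree, go back to Manetti \cite{Ma03}.

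Section \ref{sec.periods} is the core of the paper. When the periods are constant, the holomorphic $2$-forms extend to $\cX$. This produces an endomorphism of the positive part of the Hodge bundle of the fibration, whose eigenvalues record the velocities of the singular fibres. An eigenform vanishes at the critical points of every fibre that moves with a different velocity, and Section \ref{sec.tame} applies.

Section \ref{sec.examples} contains the examples.

\medskip

\textbf{Notation and conventions.} All varieties are complex. A rational curve is irreducible and may be singular. We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes of a bundle on a curve. When a fibre genus $g$ is given, $O(u)$ denotes a quantity bounded in absolute value by $C(g)\,u$, with $C(g)$ depending only on $g$.

\section{Preliminaries}\label{sec.prel}

\subsection{Fibred surfaces}
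Let $f\colon S\to B$ be a relatively minimal fibration of genus $g\ge2$ over a curve of genus $b$, see \cite[Chapter III]{BHPV}. The divisor $K_f=K_S-f^*K_B$ is nef. Set
\[
\cA=f_*\omega_f,\qquad \chi_f=\deg\cA\ge0,\qquad x_f=K_f^2-4\chi_f .
\]
Then
\begin{equation}\label{eq.abs}
K_S^2-4\chi(\oo_S)=x_f+4(g-1)(b-1).
\end{equation}
We have $12\chi_f=K_f^2+e_f$, where $e_f$ is the sum over the fibres of $e_F=\chi_{\mathrm{top}}(F_\red)+2g-2$. If $F$ has $c$ components, then $c-1\le e_F\le 2g+c-1$, and all but at most $2g-2$ of the components are $(-2)$-curves.

\begin{definition}
If the general fibre is not hyperelliptic, $\nu=\nu(f)$ is the number of rational curves with $K_S\Gamma\le4$ contained in fibres, and a singular fibre is \emph{good} if it contains none of them. If the general fibre is hyperelliptic, $\nu$ is the number of $(-2)$-curves contained in fibres, and every singular fibre is \emph{good}.
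\end{definition}

In the non-hyperelliptic case a good fibre has $e_F=O(1)$, and the other fibres contribute $O(\nu)$ to $e_f$.

\begin{lemma}\label{lem.base}
Let $\rho\colon B'\to B$ be a cover of degree $n=O(1)$, whose ramification divisor $\mathfrak r$ has degree $O(1)$. Let $f'$ be the relatively minimal model of the pull-back of $f$. Then $\rho^*\cA(-\mathfrak r)\subset f'_*\omega_{f'}$ and
\[
K_{f'}^2=nK_f^2+O(1),\qquad \chi_{f'}=n\chi_f+O(1),\qquad \nu(f')=O(1+\nu).
\]
\end{lemma}
\begin{proof}
There are inclusions $(\rho^*f_*\omega_f^m)(-m\mathfrak r)\subset f'_*\omega_{f'}^m\subset\rho^*f_*\omega_f^m$. The first is the pull-back of pluricanonical forms and the second is \cite[Lemma 3.2]{Vi83}. Taking degrees for $m=1,2$ gives the first two estimates. Hence $e_{f'}=ne_f+O(1)$. So the fibres over the branch points contribute $O(1+\nu)$ to $e_{f'}$, and they have $O(1+\nu)$ components. The other fibres are unchanged.
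\end{proof}

\subsection{Xiao's method}
Let $F$ be a non-hyperelliptic curve. We call a subspace of $H^0(K_F)$ \emph{ordinary} if it is neither $H^0(K_F)$ nor of the form $H^0(K_F-p)$.

\begin{lemma}\label{lem.xiao}
Let $f$ be a non-hyperelliptic fibration, not necessarily relatively minimal. Let $D$ be a divisor restricting to $K_F$ on a general fibre. Let $P$ be a $\QQ$-divisor such that $P-D$ is effective and vertical, and such that $P\Gamma\ge0$ for every irreducible curve $\Gamma$ with $D-\Gamma$ pseudo-effective. Let $0\ne\cE\subset f_*\oo(D-U)$, with $U\ge0$, be a nef subsheaf with ordinary general fibre. Then
\[
DP\ge4\deg\cE+PU.
\]
\end{lemma}
\begin{proof}
Let $\cE_1\subset\dots\subset\cE_n=\cE$ be the Harder--Narasimhan filtration, with ranks $r_i$ and successive slopes $\mu_1>\dots>\mu_n\ge0$. After blowing up, the image of $f^*\cE_i\to\oo(D)$ is $\oo(D-Z_i)$, with $Z_1\ge\dots\ge Z_n\ge U$, and $N_i=D-Z_i-\mu_iF$ is nef \cite{X87}. Put $d_i=N_iF$, $d_{n+1}=2g-2$ and $\mu_{n+1}=0$. For $i<j\le n$ we have
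\[
N_j^2\ge N_i^2+(d_i+d_j)(\mu_i-\mu_j),\qquad DP\ge N_i^2+(d_i+d_{n+1})\mu_i+PU,
\]
and the second inequality holds for $i=n$ as well. Therefore
\begin{equation}\label{eq.chain}
DP-PU\ge\sum_{i=1}^n(d_i+d_{i+1})(\mu_i-\mu_{i+1}),
\end{equation}
and the same holds after omitting some of the indices $2,\dots,n$. We compare this with $4\deg\cE=\sum4r_i(\mu_i-\mu_{i+1})$.

Clifford's theorem gives $d_i\ge2r_i-1$ if $r_i\ge2$, and by assumption $d_n=2g-2$ if $r_n=g-1$. So $d_i+d_{i+1}\ge4r_i$ for all $i$, except for $i=1$ when $(r_1,r_2,d_2)=(1,2,3)$. In that case $g\ge4$ and $d_3\ge5$.

If $d_3\ge6$, add $\frac23$ of \eqref{eq.chain} to $\frac13$ of the inequality with the index $2$ omitted. The first two coefficients become at least $4$ and $8$.

If $d_3=5$, then $r_3=3$ and $F$ is a trigonal curve birational to a plane quintic, so $g\le5$. As $\cE$ is ordinary, $g=5$ and $d_4=8$. Add $\frac45$ of \eqref{eq.chain} to $\frac15$ of the inequality with $2$ and $3$ omitted. The first three coefficients become $4$, $8$ and $12$.
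\end{proof}

\section{Fibrations of bounded genus}\label{sec.pencil}

\begin{proposition}\label{prop.pencil}
For every $\varepsilon>0$ there is $g_0$ such that every minimal surface of general type with $K^2\le(4-\varepsilon)\chi$ and $\chi$ sufficiently large has a fibration of genus at most $g_0$.
\end{proposition}

Let $S$ be such a surface, $W=H^0(K_S)$ and $N=\dim W\ge2$. Consider the Koszul differential on the whole exterior algebra,
\[
\partial\colon{\textstyle\bigwedge^\bullet}W\otimes W\longrightarrow{\textstyle\bigwedge^\bullet}W\otimes H^0(2K_S),\qquad \kappa:=2^{-N}\dim\ker\partial .
\]

\begin{lemma}\label{lem.lower}
We have $16\kappa\ge4\chi-K_S^2$.
\end{lemma}
\begin{proof}
Let $S'\to S$ be a blow-up on which the moving part $|M|$ of $|K_S|$ is free. Let $L$ be the pull-back of $K_S$ and write $K_{S'}=L+E$. Put $\cM=\ker(W\otimes\oo\to\oo(M))$ and $G=\bigwedge^\bullet\cM$. Then $G^*\cong G(M)$ and
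\[
\mathrm{ch}(G)=\frac{2^N}{1+e^M}=2^{N-1}\Big(1-\frac M2\Big).
\]
By Riemann--Roch,
\[
\chi(G(L))=2^{N-1}\Big(\chi-\frac{ML}4+\frac{ME}4\Big)\ge2^{N-1}\Big(\chi-\frac{K_S^2}4\Big).
\]
By Serre duality, $h^2(G(L))=h^0(G(M+E))$. Both $|L|$ and $|M+E|$ have moving part $|M|$, and $G$ is the kernel of the Koszul map $\bigwedge^\bullet W\otimes\oo\to\bigwedge^\bullet W\otimes\oo(M)$. Hence $h^0(G(L))=h^2(G(L))=2^N\kappa$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem.upper}
Let $m$ be the largest multiplicity of a canonical curve at a general point of $S$. Then $\kappa\le\frac32\sqrt{(m+1)N}$.
\end{lemma}
\begin{proof}
Choose local coordinates and a trivialization of $K_S$, and expand the elements of $W$ at a general point $z$. Order the monomials $u^iv^j$ by total degree and then by $j$. Let $\Pi$ be the set of lowest monomials of the nonzero elements of $W$. It has $N$ elements, all of degree at most $m$.

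A basis of $W$ with these lowest monomials can be chosen to depend holomorphically on $z$. Differentiating it with respect to $z$, we see that $\Pi$ contains every divisor of each of its elements. So $\Pi=\{u^iv^j : i<\ell_j\}$, with $m+1\ge\ell_0\ge\ell_1\ge\dots$ and at most $m+1$ nonzero $\ell_j$.

Rescaling $u$ and $v$ with suitable weights degenerates $W$ to the span of $\Pi$, and $\dim\ker\partial$ can only increase. So assume that $W$ is this span. Write $\partial=\sum_av^a\partial_a$, where $\partial_a$ is the Koszul differential of the $a$-th row of $\Pi$. The kernel consists of the tuples $(w_j)$, with $w_j\in\bigwedge^\bullet W\otimes\CC[u]_{<\ell_j}$, such that
\[
\sum_{a+j=n}\partial_aw_j=0\quad\text{for all }n.
\]
Its dimension does not change if $\partial_aw_j$ is multiplied by $t^{2a^2+a+2j^2}$ with $t\ne0$, since this amounts to rescaling the rows of $W$ and the unknowns. For $n=2j$ the smallest exponent occurs only in the term $\partial_jw_j$, and for $n=2j-1$ only in $\partial_{j-1}w_j$. Letting $t\to0$, we may replace the equations by
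\[
\partial_jw_j=\partial_{j-1}w_j=0\qquad(j\ge1).
\]

On $\PP^1$, the kernel of the evaluation map of $\oo(\ell-1)$ is $\oo(-1)^{\ell-1}$. So for $j\ge1$ and $\ell_j>0$ the space of solutions $w_j$ is
\[
H^0\big(\PP^1,\ {\textstyle\bigwedge^\bullet}(\oo(-1)^{\ell_j+\ell_{j-1}-2})\otimes\oo(\ell_j-1)\big)\otimes{\textstyle\bigwedge^\bullet}\CC^{N-\ell_j-\ell_{j-1}} .
\]
Its dimension is $2^{N-2}$ times the expectation of $\max(\ell_j-X,0)$, where $X$ counts the heads in $\ell_j+\ell_{j-1}-2$ tosses of a fair coin. The expectation does not decrease if we toss only $2\ell_j-2$ times. Then $X$ has mean $\ell_j-1$ and variance less than $\ell_j$, so the expectation is at most $1+\sqrt{\ell_j}\le2\sqrt{\ell_j}$. Thus $\kappa\le\ell_0+\frac12\sum\sqrt{\ell_j}$. Both $\ell_0$ and $\sum\sqrt{\ell_j}$ are at most $\sqrt{(m+1)N}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.pencil}]
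Noether's inequality gives $N\le2\chi+2$. So the two lemmas give $K_S^2/m\le A$ for large $\chi$, with $A$ depending only on $\varepsilon$. Take a very general point $z$ and a canonical curve of multiplicity $m$ at $z$. It has a component $\Gamma$, of multiplicity $\mu\ge1$ at $z$, with $K_S\Gamma\le A\mu$. By \cite{EL93} and the index theorem,
\[
\mu(\mu-1)\le\Gamma^2\le A^2\mu^2/K_S^2 .
\]
For $K_S^2>2A^2$ this forces $\mu=1$ and $\Gamma^2=0$. Since $z$ is very general, $\Gamma$ moves in a covering family. Hence it is a general fibre of a fibration, with $2g-2\le A$.
\end{proof}

\section{Tame forms and the slope}\label{sec.tame}

Let $f\colon S\to B$ be as in Section \ref{sec.prel}. The image of $\Omega^1_S\to\omega_f$ is $J\omega_f$, where the ideal $J$ is locally generated by the partial derivatives of $f$. Its divisorial part is $R=\sum(F-F_\red)$. Choose a blow-up $\wt S\to S$ on which $J$ becomes $\oo(-Z)$.

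\begin{definition}
A local section of $\cA$ is \emph{tame} at a fibre $F$ if its pull-back to $\wt S$ vanishes on the part of $Z$ over $F$. Equivalently, near $F$ its coefficient lies in the integral closure of $J$. We denote by $\At\subset\cA$ the sheaf of sections that are tame at all good fibres.
\end{definition}

Let $s$ be a local coordinate on $B$ vanishing under $F$. Along each component of the fibre of $\wt S$, a transversal derivative of $s$ lies in $J\oo_{\wt S}$ and has smaller order than $s$. So all sections of $s\cA$ are tame at $F$.

This section proves the following two results.

\begin{proposition}\label{prop.one}
If $\At$ contains a line bundle of degree at least $-a$, with $a\ge0$, then $x_f\ge-2a(g-1)-O(\nu)$.
\end{proposition}

\begin{proposition}\label{prop.several}
Let $b=O(1)$ and $k\ge2$. Let $\cA_1\oplus\dots\oplus\cA_k\subset\cA$ be nonzero subsheaves with $\mu_{\min}(\cA_i)\ge-O(1)$ and $\sum\deg\cA_i\ge\chi_f-O(1)$. Assume that at each good fibre, with $O(1)$ exceptions, at least $k-1$ of the $\cA_i$ are tame. If $f$ is not hyperelliptic, assume also that all $\cA_i$ have ordinary general fibre. Then $x_f\ge-O(1+\nu)$.
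\end{proposition}

When $b=O(1)$, Riemann--Roch shows that every bundle on $B$ of rank at most $g$ contains a line bundle of degree at least $\mu_{\max}-O(1)$. We use this freely.

\subsection{The non-hyperelliptic case}

\begin{lemma}\label{lem.count}
Assume that $f$ is not hyperelliptic. Let $\Sigma$ be a set of good fibres and $e_\Sigma=\sum_{F\in\Sigma}e_F$. Let $U\ge0$ be a vertical divisor disjoint from these fibres. Let $0\ne\cE\subset f_*\omega_f(-U)$ be tame at every $F\in\Sigma$.
\begin{itemize}
\item[$\boldsymbol{(i)}$] If $\cE$ is a line bundle of degree at least $-a$, with $a\ge0$, then
\[2K_f^2\ge e_\Sigma+2K_fU-6a(g-1).\]
\item[$\boldsymbol{(ii)}$] If $b=O(1)$, $\mu_{\max}(\cE)\ge-O(1)$ and $\cE$ has ordinary general fibre, then
\[2K_f^2\ge e_\Sigma+2K_fU+8\deg\cE-O(1).\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $Z_\Sigma$ and $R_\Sigma$ be the parts of $Z$ and $R$ over $\Sigma$. On $\wt S$ put $D=K_f-Z_\Sigma$ and $P=\frac12(K_f+D)$, omitting pull-backs. Near $\Sigma$ we have $J=I\cdot\oo(-R_\Sigma)$, where $I$ is a local complete intersection ideal of finite colength $l$. So $Z_\Sigma^2=R_\Sigma^2-l$. The Zeuthen--Segre formula \cite{Iv70} reads $e_\Sigma=l+R_\Sigma(K_f-R_\Sigma)$. Hence
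\begin{equation}\label{eq.DP}
2DP=2K_f^2-e_\Sigma-2K_fR_\Sigma\le2K_f^2-e_\Sigma .
\end{equation}

We claim that $P$ is non-negative on vertical curves. This is clear outside $\Sigma$, and on curves contracted in $S$. Let $\Gamma$ be a component of a fibre in $\Sigma$, with strict transform $\wt\Gamma$ and normalization $\bar\Gamma$ of genus $\gamma$. Near $\Sigma$ the line bundle $\oo(D)$ is a quotient of the pull-back of $\Omega^1_S$, and along $\Gamma$ the kernel is generically the conormal line. So $\oo(D)|_{\bar\Gamma}$ is the image of $\Omega^1_S$ in $\Omega^1_{\bar\Gamma}$, which has colength at most $p_a(\Gamma)-\gamma$. Since $p_a(\Gamma)\le\frac12K_f\Gamma+1$, we get
\[
2P\wt\Gamma\ge K_f\Gamma+3\gamma-2-p_a(\Gamma)\ge\tfrac12K_f\Gamma+3\gamma-3 .
\]
The left side is an integer, and $\gamma\ge1$ or $K_f\Gamma\ge5$. The claim follows.

Now let $\Gamma\subset S$ be a horizontal curve such that $K_f+aF-\Gamma$ is pseudo-effective, with $a\ge0$. As $K_f+aF$ is nef, the index theorem gives $\Gamma^2\le(K_f+aF)\Gamma$. The map $\oo(-\Gamma)|_{\bar\Gamma}\to\Omega^1_S|_{\bar\Gamma}\to\oo(D)|_{\bar\Gamma}$ is nonzero, so $D\wt\Gamma\ge-\Gamma^2$. Therefore $(2P+aF)\wt\Gamma\ge0$.

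$\boldsymbol{(i)}$ The class $D+aF-U$ is numerically equivalent to an effective divisor, and $2P+aF$ is non-negative on its components. So $2DP+6a(g-1)\ge2K_fU$, and we apply \eqref{eq.DP}.

$\boldsymbol{(ii)}$ If $\mu_{\max}(\cE)\ge0$, apply Lemma \ref{lem.xiao} to the largest nef term of the Harder--Narasimhan filtration of $\cE$, and use \eqref{eq.DP}. Otherwise $\deg\cE<0$, and we apply $\boldsymbol{(i)}$ with $a=O(1)$.
\end{proof}

\begin{proof}[Proof of Propositions \ref{prop.one} and \ref{prop.several} for $f$ non-hyperelliptic]
The good fibres contribute $12\chi_f-K_f^2-O(\nu)$ to $e_f$. So Proposition \ref{prop.one} follows from Lemma \ref{lem.count} $\boldsymbol{(i)}$.

For Proposition \ref{prop.several}, let $\Sigma_i$ be the set of good fibres at which $\cA_i$ is tame. Part $\boldsymbol{(ii)}$ gives
\begin{equation}\label{eq.block}
2K_f^2\ge e_{\Sigma_i}+8\deg\cA_i-O(1+\nu).
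\end{equation}
Summing over $i$ we obtain
\[
2kK_f^2\ge(k-1)(12\chi_f-K_f^2)+8\chi_f-O(1+\nu),
\]
that is, $(3k-1)x_f\ge-O(1+\nu)$.
\end{proof}

\subsection{The hyperelliptic case}
We use the double cover description of \cite{X91}, and write $x=x_f$. Blow up the $\tau$ isolated fixed points of the hyperelliptic involution. The quotient is a smooth ruled surface $p\colon Y\to B$, with smooth branch curve $\Br\sim2L$. Let $\Br_h$ be the horizontal part of $\Br$. The vertical part consists of $\tau$ curves of square $-2$ and of $\tau'$ curves of square at most $-4$. Put $K=K_{Y/B}$ and $H=K+L$, so that $K_f^2=2H^2+\tau$ and $\chi_f=\frac12HL$.

Contract $Y$ to a $\PP^1$-bundle $Y_0$. Then $Y\to Y_0$ is the canonical resolution of the image of $\Br$. It consists of $N$ blow-ups, at points where the branch curve has multiplicity $m_i\ge2$. After elementary transformations we may assume that the horizontal part has multiplicity at most $g+1$ at all of them. Then $m_i\le g+3$, and $l_i:=\lfloor m_i/2\rfloor\le g$. The usual formulae give
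\begin{equation}\label{eq.double}
x=2KH+\tau=K\Br-2N+\tau,\qquad gx+4\chi_f=g\tau+2\sum(l_i-1)(g-l_i).
\end{equation}
Set $w=K\Br-2\tau'$. Using $H\Br=4\chi_f$ and the squares of the vertical components, we find
\begin{equation}\label{eq.wlow}
w\ge K\Br_h,\qquad w\ge4\chi_f-\tfrac12\Br_h^2 .
\end{equation}

\begin{lemma}\label{lem.w}
The following holds:
\begin{itemize}
\item[$\boldsymbol{(i)}$] if $g\ge3$, then $(g-2)w\le(2g-2)x+4\chi_f-2\tau+O(\nu)$;
\item[$\boldsymbol{(ii)}$] if $g=2$, then $w\le4x+6\chi_f+O(\nu)$;
\item[$\boldsymbol{(iii)}$] if $0\le\Br'\le\Br_h$ has degree $n'$ over $B$, then
\[
3K\Br'+\Br'^2\ge n'(3\chi_f+x)\ \text{ for }g=2,\qquad
4K\Br'+\Br'^2\ge n'(2\chi_f+x-\tau)\ \text{ for }g=3.
\]
\end{itemize}
\end{lemma}
\begin{proof}
If $m_i=2$, the strict transform of the exceptional curve has $H$-degree $0$, so it is covered by $(-2)$-curves of $S$. Hence there are at most $\nu$ such centres. If $m_i$ is odd, the exceptional curve is a vertical component of $\Br$.

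$\boldsymbol{(i)}$ The equality $l_i=g$ occurs only for $g=3$ and $m_i=6$. Such a centre has horizontal multiplicity $4$ and lies on two vertical branch components, neither of which comes from a triple point. Each vertical component contains at most two such centres. Therefore at most $\tau+\tau'$ centres have $m_i=3$ or $l_i=g$. So $N\le N'+\tau+\tau'+\nu$, where $N'$ counts the centres with $2\le l_i\le g-1$. By \eqref{eq.double}, $w\le x+2N'+\tau+2\nu$ and $2(g-2)N'\le gx+4\chi_f-g\tau$. The claim follows.

$\boldsymbol{(ii)}$ Here \eqref{eq.double} gives $\tau=x+2\chi_f$. Each of the $\tau'$ curves corresponds to a smooth rational curve on $S$ of even multiplicity in its fibre. It is a $(-2)$-curve, or else a $(-3)$-curve, in which case the other components of the fibre are $(-2)$-curves. So $\tau'\le2\nu$. Every centre with $m_i\ge3$ creates a vertical branch component or lies on one, and a component of square $-c$ accounts for $c$ centres in this way. Hence $N\le2\tau+O(\nu)$ and $w\le x+3\tau+O(\nu)$.

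$\boldsymbol{(iii)}$ If a divisor $X$ has degree $0$ on the fibres of $p$, then $p_*\oo(X)$ is a line bundle of degree at least $\frac12X(X-K)$. Hence $X\Br'\ge\frac12n'X(X-K)$. For $g=3$ take $X=2K+L$, for which $X(X-K)=2\chi_f+x-\tau$. For $g=2$ take $X=3K+2L-A$, where $A$ is the sum of the $\tau$ curves of square $-2$ above. Then $\frac12X(X-K)=\chi_f+\tau=3\chi_f+x$.
\end{proof}

\begin{proof}[Proof of Propositions \ref{prop.one} and \ref{prop.several} for $f$ hyperelliptic]
We write $\Br_h=\Gamma+\Br'$, with degrees $n$ and $n'$ over $B$, as follows. If $\Br_h^2\le0$, put $\Gamma=0$. Otherwise let $\Gamma$ be a component with $\Gamma^2>0$. Since $\Gamma\Br'=0$, the index theorem then gives $n^2\Br'^2\le-n'^2\Gamma^2$, so $n>n'$ and $n\ge g+2$. In both cases $\Br'^2\le0$.

Let $C\subset S$ be the curve of fixed points over $\Gamma$. We have $\Gamma^2=2C^2$ and $K\Gamma=K_fC-C^2$, and the ramification divisor of $C\to B$ has degree $K_fC+C^2$. As $f$ is invariant under the involution, $J\oo_C$ is the ideal of this divisor. So a form that is tame at $F$ vanishes on the ramification divisor along $F$. Moreover no nonzero form vanishes identically on $C$, because a canonical divisor contains at most $g-1$ distinct Weierstrass points.

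In Proposition \ref{prop.one} we thus have $K_fC+an\ge K_fC+C^2$, whence $\Br_h^2\le4a(g+1)$. For $g\ge3$, \eqref{eq.wlow} and Lemma \ref{lem.w} $\boldsymbol{(i)}$ give $(g-1)x\ge-a(g+1)(g-2)-O(\nu)$, which suffices. For $g=2$, part $\boldsymbol{(iii)}$ applied to $\Br_h$ gives $w\ge6\chi_f+2x-4a$, and then part $\boldsymbol{(ii)}$ gives $x\ge-2a-O(\nu)$.

In Proposition \ref{prop.several}, take the two sheaves $\cA_i$ with largest $\mu_{\max}$. They contain line bundles whose degrees $\mu_1,\mu_2$ satisfy $(g-1)(\mu_1+\mu_2)\ge\chi_f-O(1)$. With $O(1)$ exceptions, at each singular fibre one of the two is tame. So $2K_fC-n(\mu_1+\mu_2)\ge K_fC+C^2-O(1)$, and
\[
K\Gamma\ge\frac{n}{g-1}\,\chi_f-O(1).
\]
Suppose $g\ge4$. If $\Gamma=0$, then $w\ge4\chi_f$. Otherwise, since $K\Br'=H\Br'-\frac12\Br'^2\ge0$,
\[
w\ge\frac{g+2}{g-1}\,\chi_f-O(1)\ge\frac4{g-2}\,\chi_f-O(1).
\]
In both cases Lemma \ref{lem.w} $\boldsymbol{(i)}$ gives the result. For $g=3$, part $\boldsymbol{(iii)}$ gives $w\ge4\chi_f+\frac{n'}4(x-\tau)-O(1)$ with $n'\le8$. For $g=2$, it gives $w\ge6\chi_f+\frac{n'}3x-O(1)$ with $n'\le6$. Comparing with $\boldsymbol{(i)}$ and $\boldsymbol{(ii)}$ respectively, we get $x\ge-O(1+\nu)$.
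\end{proof}

\section{Families with constant periods}\label{sec.periods}

\begin{theorem}\label{fibred}
Let $\pi\colon\cX\to T$ be a non-isotrivial smooth projective family of minimal surfaces of general type over a smooth connected algebraic curve, with constant periods. If its geometric generic fibre has a fibration $f$ of genus $g$, then
\[
K^2\ge4\chi-O(1+\nu(f)).
\]
\end{theorem}

In the proof we may assume that $\chi$ is large in terms of $g$. We freely replace $T$ by an affine open subset of a finite cover. In this way the objects constructed on the geometric generic fibre spread out over $T$, and $T$ has an \'etale coordinate $t$. We denote by $S$ a general fibre of $\pi$.

\subsection{The velocities of the singular fibres}
The Hodge structure on $H^1$ of the base of $f$ is constant. So, by Torelli's theorem for curves, we may assume that the fibrations form a morphism $\cX\to B\times T$. We may also assume that their critical values form disjoint sections $s_j(t)$. The \emph{velocity} of the $j$-th singular fibre is the tangent vector $\dot s_j$ to $B$.

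The monodromy on $H^2(S,\ZZ)$ preserves the Hodge metric, so it is finite. We may thus assume that the flat sections of $\pi_*\omega_{\cX/T}$ are algebraic. The connecting map of
\[
0\to\Omega^1_{\cX/T}\wedge dt\to\Omega^2_\cX\to\omega_{\cX/T}\to0
\]
on $\pi_*\omega_{\cX/T}$ is the differential of the period map. So every section $\omega$ of $\omega_{\cX/T}$ lifts to a $2$-form $\wt\omega$ on $\cX$. We have $d\wt\omega=\nabla\omega\wedge dt$, where $\nabla$ is the Gauss--Manin derivative.

Put $E=\Omega^2_\cX|_S$, and identify $K_\cX|_S$ with $K_S$ by means of $dt$. A local section $\wt\omega$ of $E$ determines sections $\omega$ of $K_S$ and $\beta$ of $\omega_f$ by
\[
\omega=\wt\omega\wedge dt,\qquad \beta\otimes ds=\wt\omega\wedge ds,
\]
where $s$ is a local coordinate on $B$. Away from the critical points of $f$, both vanish exactly when $\wt\omega$ is a multiple of $ds\wedge dt$. For a vector field $\lambda$ on $B$, the product $\lambda\omega$ is a section of $\omega_f$.

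\begin{lemma}\label{lem.velocity}
Let $\wt\omega$ be a section of $f_*E$ near $s_j$, and let $\lambda$ be a local vector field with $\lambda(s_j)=\dot s_j$. Then $\beta-\lambda\omega$ is tame at the fibre over $s_j$.
\end{lemma}
\begin{proof}
This is an instance of Teissier's idealistic Bertini theorem \cite{Te77}; we recall the argument. Put $h=s-s_j(t)$ and take local coordinates $u,v,t$ on $\cX$. Modulo $h\cA$, our form is $\wt\omega\wedge dh$, whose coefficient lies in $(h_u,h_v,h_t)$.

Take a smooth blow-up of $\cX$ on which $(h_u,h_v)$ is invertible. Since $S$ is general, it suffices to show that $\mathrm{ord}\,h_t\ge\mathrm{ord}(h_u,h_v)$ along every prime divisor that lies in $\{h=0\}$ and dominates $T$. Differentiating $h$ transversally to this divisor with $t$ fixed gives $\mathrm{ord}\,h>\mathrm{ord}(h_u,h_v)$. At a general point of the divisor, choose a vector field $\xi$ tangent to it with $\xi(t)=1$. Then $\xi(h)=h_t+\xi(u)h_u+\xi(v)h_v$ has order at least $\mathrm{ord}\,h$, and the inequality follows.
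\end{proof}

By Proposition \ref{prop.one} and \eqref{eq.abs}, we may assume from now on that
\begin{equation}\label{eq.star}
H^0(\At(A))=0\quad\text{whenever}\quad\deg A\le\max(2b-2,0)+2g+1 .
\end{equation}
Put $\cG=f_*K_S=\cA\otimes K_B$ and $W=H^0(\cG)$. Let $\cG_+\subset\cG$ be the subsheaf generated by $W$. By Lemma \ref{lem.velocity} and \eqref{eq.star}, the form $\beta=\beta(\omega)\in H^0(\cA)$ depends only on $\omega\in W$, and not on its lift.

\begin{lemma}\label{lem.phi}
There are a globally generated subsheaf $\cG_1\subset\cG_+$ and a homomorphism $\varphi\colon\cG_1\to\cG_1\otimes T_B$ such that:
\begin{itemize}
\item[$\boldsymbol{(i)}$] $W_1=H^0(\cG_1)$ is stable under $\nabla$, has codimension $O(1)$ in $W$, and $\beta=\varphi$ on $W_1$;
\item[$\boldsymbol{(ii)}$] $\cG_1=\cG_+$ if $\cG_+$ has rank $g$;
\item[$\boldsymbol{(iii)}$] $\varphi=0$ if $b\ge2$.
\end{itemize}
In particular $\deg\cG_1\ge\dim W_1-g\ge\chi-O(1)$.
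\end{lemma}
\begin{proof}
Let $b\ge2$. By \eqref{eq.star}, $W$ injects into the direct sum of the stalks of $(\cA/\At)\otimes K_B$. For $\alpha\in H^0(K_B)$, Lemma \ref{lem.velocity} shows that the endomorphism $\omega\mapsto\alpha\beta(\omega)$ of $W$ is induced by the scalars $\alpha(\dot s_j)$ on these stalks. So these endomorphisms are simultaneously diagonalizable. On a common eigenvector the eigenvalue is linear in $\alpha$, hence vanishes for some $\alpha\ne0$. Therefore $\beta=0$, and we take $\cG_1=\cG_+$.

Let $b\le1$. Let $\cG'\subset\cG\oplus\cA$ be generated by the pairs $(\omega,\beta(\omega))$, and let $\cK$ be the kernel of $\cG'\to\cG_+$. By Lemma \ref{lem.velocity}, $\cK\subset\At$. As $H^0(\cG')\to W$ is onto, $h^1(\cK)\le h^1(\cG')\le2g$. If $\cK\ne0$, then $\cK(A)$ has a section for $\deg A=2g+1$, against \eqref{eq.star}. So $\beta$ comes from a homomorphism $\varphi\colon\cG_+\to\cG\otimes T_B$. If $b=1$, then $\varphi$ preserves $\cG_+$, and we take $\cG_1=\cG_+$.

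If $b=0$, write $\cG=\bigoplus\oo(a_i)$. Let $c\ge0$ be the least integer such that $\cG_1=\bigoplus_{a_i\ge c}\oo(a_i)$ satisfies $\varphi(\cG_1)\subset\cG_1(2)$. This inclusion holds if no $a_i$ equals $c-1$ or $c-2$, so $c\le2g$.

It remains to prove that $W_1$ is stable. Let $\sum h_i\omega_i=0$, where the $\omega_i$ are sections of $W_1$ over $T$ and the $h_i$ are rational functions on $B\times T$. Then $\sum h_i\beta(\omega_i)=0$ too. So $\sum h_i\wt\omega_i$ is pulled back from $B\times T$, and it is closed. Differentiating, we see that $\sum h_i\nabla\omega_i$ is a combination of the $\omega_i$ and the $\varphi(\omega_i)$. Thus $\nabla$ induces a homomorphism $\cG_1\to\cG/\cG_1$, which is zero for degree reasons.
\end{proof}

Suppose that $\lambda\in H^0(T_B)$ is an eigenvalue of $\varphi$. Let $E_\lambda\subset E$ be the subsheaf where $\beta=\lambda\omega$. It consists of the forms divisible by $ds-\lambda(s)\,dt$. Hence on a general fibre $F$ we have an extension
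\begin{equation}\label{eq.ext}
0\to\oo_F\cdot ds\wedge dt\to E_\lambda|_F\to K_F\to0 ,
\end{equation}
whose class $\theta_\lambda\in H^1(T_F)$ is, up to sign, the Kodaira--Spencer class of $F$ in the direction $\partial_t+\lambda$. Every eigenform lifts to $E_\lambda$, so it is killed by $\theta_\lambda$.

\subsection{The case where $\varphi$ is a scalar}
Assume $\varphi=\lambda\cdot\mathrm{id}$, and let $V\subset H^0(K_F)$ be the general fibre of $\cG_1$.

Suppose $\dim V=1$. If $g\ge3$, then $K_S^2\ge(2g-2)\deg\cG_1$ and we are done. If $g=2$, then $|K_S|$ is composed with $f$ by Lemma \ref{lem.phi} $\boldsymbol{(ii)}$, and $K_S^2\ge4p_g-6$ by a theorem of Xiao \cite{X85}; see also \cite{Pi}.

If $F$ is not hyperelliptic and $V$ is ordinary, Lemma \ref{lem.xiao} with $D=P=K_S$ gives $K_S^2\ge4\deg\cG_1$.

In the remaining cases $\dim V\ge2$. We claim that $\theta_\lambda$, as a functional on $H^0(2K_F)$, vanishes on $H^0(2K_F-\mathfrak z)$, where $\mathfrak z$ is the fixed divisor of $V$.

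If $F$ is not hyperelliptic, then $V$ is $H^0(K_F)$ or $H^0(K_F-p)$, and the claim follows from Noether's theorem. If $F$ is hyperelliptic, then $\theta_\lambda$ is invariant under the involution, so it is a functional on binary forms of degree $2g-2$. If it is nonzero, its apolar ideal is generated by two forms whose degrees add up to $2g$. The space $V$ lies in the part of degree $g-1$ of this ideal, so it consists of multiples of the smaller generator. This proves the claim.

So \eqref{eq.ext} splits over $K_F(-\mathfrak z)$. Apply this to the generic fibre of $\cX\to B\times T$, and let $\omega_0,\omega_1,\dots$ be a flat basis of $W_1$. After adding rational $2$-forms pulled back from $B\times T$, the lifts become proportional, say $\wt\omega_i=h_i\wt\omega_0$. They are still closed, so $dh_i\wedge\wt\omega_0=0$, and the $h_i$ generate a field of transcendence degree at most $2$.

Since $\dim V\ge2$ and $\dim W_1>g$, the map of $S$ given by $W_1$ is generically finite. So we may assume that $h_1,h_2$ are algebraically independent on $S$. Then $\wt\omega_0=u\,dh_1\wedge dh_2$, and closedness shows that $u$ is algebraic over $\CC(h_1,h_2)$.

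Let $Y$ be a smooth projective surface with function field $\CC(u,h_1,h_2,\dots)$. The general $S$ dominates $Y$, and $W_1$ is pulled back from rational $2$-forms on $Y$, which must be holomorphic. So $Y$ is of general type and $p_g(Y)\ge\chi-O(1)$. Take $Y$ minimal. As $\pi$ is not isotrivial, $S\dashrightarrow Y$ has degree at least $2$. By Noether's inequality,
\[
K_S^2\ge2K_Y^2\ge4p_g(Y)-8\ge4\chi-O(1).
\]

\subsection{The case where $\varphi$ is not a scalar}
Now $b\le1$, so we must show that $x_f\ge-O(1+\nu)$. Let $\rho\colon B'\to B$ correspond to the splitting field of the characteristic polynomial of $\varphi$. Let $\lambda_1,\dots,\lambda_k\in H^0(\rho^*T_B)$ be the distinct eigenvalues. The degree of $\rho$ is at most $g!$, and $\prod_{i<l}(\lambda_i-\lambda_l)$ has $O(1)$ zeros. So the ramification divisor $\mathfrak r$ has degree $O(1)$.

Let $s_j$ lie under a good fibre. Trivialize $T_B$ near $s_j$, and let $q$ be the natural map from $\cG_1$ to the stalk of $\cA/\At$ at $s_j$. Lemma \ref{lem.velocity} says that
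\begin{equation}\label{eq.eigen}
q\circ\varphi=\dot s_j\,q .
\end{equation}
Hence either $q=0$, or $\dot s_j$ is an eigenvalue of $\varphi(s_j)$. It follows that $\prod_l(\varphi-\lambda_l)$, which is defined over $B$, maps $\cG_1$ into $\At\otimes T_B^{k-1}$. By \eqref{eq.star} it is zero. So $\varphi$ is generically semisimple and $k\ge2$.

Put $\cA_+=\cG_1\otimes T_B\subset\cA$, and let $\cA_i$ be the image of
\[
\prod_{l\ne i}(\varphi-\lambda_l)\colon\ \rho^*(\cA_+\otimes T_B^{1-k})\longrightarrow\rho^*\cA_+ .
\]
It has the rank of the $\lambda_i$-eigenspace, and $\mu_{\min}(\cA_i)\ge-O(1)$. By Lagrange interpolation, $\bigoplus\cA_i$ has colength $O(1)$ in $\rho^*\cA_+$. By \eqref{eq.eigen}, over any point of $B'$ outside $\mathfrak r$ whose fibre is good, at least $k-1$ of the $\cA_i$ are tame.

Lemma \ref{lem.base} and Proposition \ref{prop.several}, applied to the sheaves $\cA_i(-\mathfrak r)$, now finish the proof, except in the following case.

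\subsection{The exceptional eigenspace}
Assume that $F$ is not hyperelliptic and that $\cA_1$ has general fibre $H^0(K_F-p)$. Then $k=2$ and the two eigenspaces have different dimensions, so $B'=B$. The point $p$ defines a section of $f$, and $\cA_1\oplus\cA_2$ has colength $O(1)$ in $\cA$. Write $\lambda=\lambda_1$.

\medskip

\emph{Suppose first that $\theta_\lambda=0$.} Consider a good fibre, over $s_j$, at which $\cA_2$ is not tame. There $\cA_1$ is tame, and $\dot s_j\ne\lambda(s_j)$ by \eqref{eq.eigen}. The moduli of the fibres are constant along the integral curves of $\partial_t+\lambda$, which cross $s_j(t)$ transversally. So $f$ has potentially good reduction at $s_j$. In other words, near $s_j$ the surface is birational to $\mathcal C/\ZZ_n$, where $\mathcal C$ is a smooth family over a disc, $n\ge2$, and $\ZZ_n$ acts faithfully on the disc and on the central fibre $C_0$.

The sections of $\cA$ are the invariant relative forms on $\mathcal C$ with a pole of order at most $n-1$ along $C_0$. The tame ones have no pole, because $1$-forms on $S$ pull back to holomorphic forms. So $\cA/\At$ has length at least $g-g(C_0/\ZZ_n)$ at $s_j$. As $f$ has a section, the group has a fixed point on $C_0$, and this length is at least $g/2>1$.

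But the length is at most $1$ if $\cA_1$ is saturated in $\cA$ at $s_j$. So there are only $O(1)$ such fibres. A twist of $\cA_2$ of degree at least $-O(1)$ then lies in $\At$, and Proposition \ref{prop.one} concludes.

\medskip

\emph{Suppose now that $\theta_\lambda\ne0$.} Since $\cA_2$ is ordinary, it is enough to prove \eqref{eq.block} for $\cA_1$. We use the adjoint construction of \cite{CP95}; compare \cite{GA}.

Each local section $\omega$ of $\cA_1\otimes K_B$ has a unique lift $\wt\omega$ to $E_\lambda$ whose restriction to the surface $p(B\times T)$ vanishes. By Noether's theorem \eqref{eq.ext} splits over $K_F(-p)$. So there is an $\oo_B$-linear map $c\colon\cA_1\to\CC(B)$ such that, with $K_B$ trivialized by $ds$, the form $\wt\omega-c(\omega)\,ds\wedge dt$ lies in this copy of $K_F(-p)$.

Since \eqref{eq.ext} does not split, $K_F(-p)$ is a subbundle of $E_\lambda|_F$, and its fibre at $p$ is spanned by $ds\wedge dt$. So $c(\omega)\ne0$ when $\omega|_F$ has a simple zero at $p$, and $c\ne0$. For $\omega'\in\ker c$ we have
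\begin{equation}\label{eq.adjoint}
\omega'\wt\omega-\omega\wt\omega'=c(\omega)\,\omega'\,ds\wedge dt .
\end{equation}

The left side is holomorphic, and the divisor of zeros of $ds\wedge dt$ on $S$ is $R$. So if $c$ has a pole of order $n\ge1$ under a fibre $F$, then near $F$ all sections of $\ker c$ vanish on $(n-1)F+F_\red$. They vanish on $nF$ if $F$ is smooth. The same is true if $\cA_1$ is tame at $F$, because then the left side of \eqref{eq.adjoint} vanishes on $R$.

Now $\ker c$ is nonzero and saturated in $\cA_1$, which has colength $O(1)$ in its saturation. Hence the total order of the poles of $c$ is at most $\#\Sigma^*+O(1+\nu)$, where $\Sigma^*$ is the set of good fibres outside $\Sigma_1$ under which $c$ has a pole.

Every good fibre satisfies $K_fF_\red\ge4$. Otherwise it is non-reduced and has two or three components, all irrational, so that $-\Gamma^2\le K_f\Gamma$ for each of them. Three components would all have square $-1$, and two of them would meet, against Zariski's lemma. Two components would have multiplicities $1$ and $n\ge2$, since $f$ has a section, and the first would have square at most $-4$. This is again a contradiction.

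For $\Sigma^\circ\subset\Sigma^*$, let $\cA^\circ\subset\cA_1$ be the subsheaf on which $c$ does not attain its maximal pole order at the fibres in $\Sigma^\circ$. It has colength $\#\Sigma^\circ$, and its sections vanish on $U=\sum_{F\in\Sigma^\circ}F_\red$. For $\Sigma^\circ=\emptyset$ we have $\mu_{\min}(\cA^\circ)\ge-O(1)$. For $\Sigma^\circ=\Sigma^*$, the quotient $c(\cA^\circ)$ shows that $\mu_{\min}(\cA^\circ)\le O(1+\nu)$. Adding one fibre lowers $\mu_{\min}$ by at most $1$, so some $\Sigma^\circ$ satisfies both bounds.

For this choice, let $\cE$ be the penultimate term of the Harder--Narasimhan filtration of $\cA^\circ$, or a line subbundle of maximal degree if $\cA^\circ$ is semistable. Then $\cE$ has rank at most $g-2$, so it is ordinary. Moreover $\mu_{\max}(\cE)\ge-O(1)$ and
\[
\deg\cE\ge\deg\cA_1-\#\Sigma^\circ-O(1+\nu),\qquad K_fU\ge4\,\#\Sigma^\circ .
\]
Lemma \ref{lem.count} $\boldsymbol{(ii)}$ gives \eqref{eq.block} for $\cA_1$. This completes the proof of Theorem \ref{fibred}. \qed

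\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{prop.pencil}, the geometric generic fibre has a fibration $f$ of genus $g\le g_0$.

A non-hyperelliptic fibration has $K_f^2\ge3\chi_f$. For $g\ge4$ this follows from the slope inequality \cite{X87}, and for $g=3$ from the inclusion $\mathrm{Sym}^2\cA\subset f_*\omega_f^2$. So in case $\boldsymbol{(ii)}$ the fibration is hyperelliptic, once $\chi_0$ is large. In both cases $\nu(f)\le\delta\chi$.

If $\pi$ were not isotrivial, Theorem \ref{fibred} would give $\varepsilon\chi\le C(1+\delta\chi)$, with $C$ depending only on $g_0$. This is false for $\delta=\varepsilon/(2C)$ and $\chi>2C/\varepsilon$. So the map from $T$ to the moduli space is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
In both cases $K_S$ is ample and the hypothesis is Zariski open in families. The space $\mathrm{Def}(S)$ is the germ of an \'etale chart of the moduli stack. By \cite{CDK95}, the fibre of the period map is a union of branches of algebraic subvarieties. If it had positive dimension at $[S]$, we would get a non-isotrivial family with constant periods over an algebraic curve through $[S]$. This contradicts Theorem \ref{main}.
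\end{proof}

\section{Examples where $K^2=4\chi-4$}\label{sec.examples}

We use the classical gluing of two elliptic curves along their points of order $2$.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $7\le m\le n$. Take general binary forms $a_1,a_2,a_3$ of degree $2m$ and $b_1,b_2,b_3$ of degree $2n$, with $\sum a_i=\sum b_i=0$. Put $\Delta=a_1b_2-a_2b_1$. Let $f\colon S\to\PP^1$ be the relatively minimal model of the genus $2$ curve
\begin{equation}\label{eq.example}
y^2=\Delta\prod_{i=1}^3(b_ix^2-a_i).
\end{equation}
Note that $a_i/b_i-a_j/b_j=\pm\Delta/(b_ib_j)$ for $i\ne j$.

Over each of the $6(m+n)$ zeros of the $a_i$ and the $b_i$, the fibre is irreducible with one node. Over each of the $2(m+n)$ zeros of $\Delta$, the branch curve contains the fibre and has two ordinary quadruple points on it. After the canonical resolution and one contraction, the fibre consists of two smooth elliptic curves meeting transversally at a point. There are no other singular fibres, so $e_f=8(m+n)$.

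The substitution $x^2=a_1/b_1+\Delta X/(b_1b_2b_3)$, and the symmetric one for $x^{-2}$, give rational maps of degree $2$ from $S$ onto the elliptic surfaces
\[
E_b\colon\ Y^2=X(X-b_2)(X+b_3),\qquad E_a\colon\ Y^2=X(X-a_2)(X+a_3).
\]
They split the Jacobian of the generic fibre up to isogeny. Hence $\cA=\oo(m)\oplus\oo(n)$ and
\[
q(S)=0,\qquad \chi(\oo_S)=m+n-1,\qquad K_S^2=4(m+n)-8=4\chi(\oo_S)-4 .
\]
The system $|K_S-(m-2)F|$ has only isolated base points, so every horizontal curve has $K_S\Gamma\ge m-2\ge5$. No vertical curve is rational. Thus $S$ is minimal and has no rational curve of canonical degree at most $4$.

Now replace the $a_i$ by $a_i\circ\gamma$, with $\gamma$ in a Zariski neighbourhood of the identity in $\mathrm{SL}_2(\CC)$, and keep the $b_i$. The surfaces $E_a$ and $E_b$ do not change up to isomorphism. Since
\[
H^{2,0}(S)=H^{2,0}(E_a)\oplus H^{2,0}(E_b),
\]
the periods are constant. On the other hand, $f$ is the only genus $2$ fibration of $S$, by the bound on horizontal curves. Its critical values include the fixed zeros of the $b_i$ and the moving zeros of the $a_i\circ\gamma$. So each isomorphism class occurs for only finitely many $\gamma$.
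\end{proof}

\begin{remark}
\emph{If the $a_i$ are multiples of one form $a$ and the $b_i$ are multiples of one form $b$, then \eqref{eq.example} is birational to a product-quotient surface $(C_1\times C_2)/\ZZ_2^2$. Here $g(C_1)=2$, and $C_2$ is the bidouble cover of $\PP^1$ given by $\sqrt a$ and $\sqrt b$. For $(m,n)=(1,2)$ and general coefficients, the same equation gives double covers of $K3$ surfaces with $p_g=1$ and $q=0$. So the examples continue to unbounded $p_g$ the link between Todorov's construction and product-quotient surfaces found in \cite{LP}.}
\end{remark}

\end{document}
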